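\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\wcal}{\mathcal{W}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{On the parameter spaces\\ of algebraic equivalence}
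\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that algebraic equivalence on a fixed smooth projective variety need not be generated by families over curves of bounded genus, nor by families over varieties of bounded irregularity. This already happens for one-cycles on a product of four very general elliptic curves. We also prove that the Lawson homology of this fourfold contains the first homology of simple abelian varieties of arbitrarily large dimension. Both results come from a canonical holomorphic one-form carried by every family of one-cycles on the fourfold.
\end{abstract}
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective complex variety. Denote by $A_r(X)\subset\CH_r(X)$ the group of algebraically trivial $r$-cycles modulo rational equivalence, with rational coefficients. It is spanned by the differences $\Gamma_P-\Gamma_Q$, where $\Gamma$ is a family of $r$-cycles parametrised by a smooth projective connected variety $W$ and $P,Q\in W(\C)$. By a lemma of Weil (\cite{Weil}, see also \cite{ACV}), it suffices to take for $W$ curves, or abelian varieties. For $g\geqslant0$, let
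\[A_r(X)_{\leqslant g}\subset A_r(X)\]
be the span of the differences for which the irregularity $q(W)=\dim\Alb(W)$ is at most $g$. The \emph{boundedness problem} for algebraic equivalence asks whether $A_r(X)=A_r(X)_{\leqslant g}$ for some $g$ depending only on $X$.

The answer is yes for divisors, because of the Picard variety. It is yes in codimension two when $\CH_0(X)$ is supported on a curve, by Bloch and Srinivas (\cite{BS}). It is also yes for zero-cycles, in spite of Mumford's theorem (\cite{Mumford}), since any two points of $X$ lie on a smooth curve section of a fixed degree. The problem is the counterpart, for families mapping to the Chow group, of Murre's problem on the existence of a universal abelian variety receiving a regular homomorphism from it (\cite{Murre}).

In intermediate codimension, several finiteness properties are known to fail. Griffiths groups can have infinite rank, by Clemens (\cite{Clemens}) and, for abelian threefolds, by Nori and Bardelli (\cite{Nori89}, \cite{Bardelli}). Hu deduced from Clemens' theorem that higher Lawson homology groups can have infinite rank (\cite{Hu}), and Walker showed that Lawson homology detects algebraically trivial cycles with trivial Abel--Jacobi invariant (\cite{Walker}). These results do not decide the boundedness problem. For instance, multiplying an infinite Griffiths group by the zero-cycles of a curve gives infinitely many families, but all of them have the same parameter space.

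We solve the problem in the negative.

\begin{thm}[Theorem \ref{main} and Corollary \ref{others}]
Let $X$ be a product of four complex elliptic curves whose $j$-invariants are algebraically independent over $\Q$. Then
\[A_1(X)_{\leqslant g}\neq A_1(X)\qquad\text{for every }g.\]
Boundedness also fails for $r$-cycles on some variety of dimension $n$ whenever $1\leqslant r\leqslant n-3$, and it fails on some rational varieties.
\end{thm}

The abelian varieties responsible for this are visible in the topology of the space of all one-cycles on $X$. The fundamental group of that space is the Lawson homology group $L_1H_3(X)$, which Friedlander and Mazur endowed with the structure of a colimit of mixed Hodge structures (\cite{FM}). The cohomology of $X$ is built from four elliptic curves, yet we have the following.

\begin{thm}[Theorem \ref{lawson}]
For $X$ as above, $L_1H_3(X)\otimes\Q$ contains the Hodge structure $\HH_1(B,\Q)$ for simple abelian varieties $B$ of arbitrarily large dimension.
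\end{thm}

Why should a cycle remember the curve along which it was deformed? Write $X=A\times E$ with $A$ a threefold, and let $s$ be the modulus of $E$. A family $Z$ of one-cycles on $X$ over $W$ gives a family of zero-cycles on $A$ over $W\times E$. Following Mumford, we pull back the holomorphic three-form of $A$, but we treat $s$ as a variable. A Hodge type argument shows that the relevant component of the result is divisible by $ds$. What remains is a holomorphic one-form $\varphi(Z)$ on $W$, additive in $Z$ and functorial in $W$. It then suffices to find families whose one-form does not come from small abelian varieties. We build them from two triangles on the complex sphere, joined by an isogeny. The one-form has a nonzero period on a vanishing cycle, and the Picard--Lefschetz formula does the rest.

Several ingredients are borrowed. Differentials over a subfield were used to study cycles by Esnault and Paranjape (\cite{EP}) and by Green and Griffiths (\cite{GG}). The curves attached to triangles are double covers of the genus three curves with split Jacobian of \cite{HLP}; such curves were used to construct cycles by Buhler, Schoen and Top (\cite{BST}). Wedge products of lifted one-forms occur in the work of Collino and Pirola (\cite{CP}). The idea of producing new cycles by isogenies and separating them by monodromy is due to Nori and Bardelli (\emph{loc.\ cit.}).

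Our method needs a transcendental modulus, so it says nothing about varieties defined over $\overline\Q$. It does not decide boundedness in codimension two, nor Murre's problem.

\section*{Organisation of the paper.}

Section \ref{recoll} gathers what we need on differential forms and Chow varieties. In Section \ref{form} we define the one-form $\varphi$ and find the constraint that boundedness would impose on it. Section \ref{triangles} contains the construction of families violating this constraint. We deduce the theorems in Section \ref{applications}.

\subsection*{Notations and conventions}

Chow groups have rational coefficients. Set $\Lambda=\A^1\setminus\{\pm1\}$. For $c\in\Lambda$ we denote by $E_c$ the elliptic curve
\[y^2=2t(t^2+2ct+c^2-1),\]
and by $\omega_c$ the form $dt/y$. The family $\ecal\to\Lambda$ of these curves is a quadratic twist of the Legendre family, with Legendre parameter $(c-1)/(c+1)$.

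We fix complex numbers $a,b,a',s$ algebraically independent over $\Q$. We let $k_0\subset k$ be the algebraic closures in $\C$ of $\Q(a,b,a')$ and of $k_0(s)$, and we put
\[A=E_a\times E_b\times E_{a'},\qquad \omega_A=\omega_a\wedge\omega_b\wedge\omega_{a'},\qquad X=A_k\times_kE_s.\]
Thus $A$ is defined over $k_0$ and $X$ over $k$. Every product of four complex elliptic curves with algebraically independent $j$-invariants has the form $X_\C$. We also regard $s$ as the coordinate on $\A^1_{k_0}$.

\section{Recollections.}
\label{recoll}

\subsection{Cycles acting on forms.}
\label{mumford}

Let $Y$ be a smooth $k_0$-variety and let $Z\in\CH^3(Y\times A)$. The class of $Z$ in $\HH^3(Y\times A,\Omega^3)$ has a K\"unneth component in $\HH^0(Y,\Omega^3_{Y/k_0})\otimes\HH^3(A,\mathcal O)$. Pairing it with $\omega_A$ by Serre duality gives a form
\[Z^*\omega_A\in\HH^0(Y,\Omega^3_{Y/k_0}).\]
This is Mumford's construction (\cite{Mumford}, \cite[Chapter 10]{Voisin}). It has the following properties.
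\begin{enumerate}
\item It is additive in $Z$, and commutes with pullback along morphisms of smooth varieties and with extension of the ground field.
\item If $Z=(\pi,f)_*[K]$, with $\pi\colon K\to Y$ finite \'etale and $f\colon K\to A$ a morphism, then $Z^*\omega_A$ is the trace of $f^*\omega_A$ along $\pi$.
\item Over $\C$, if $Y$ is projective, it is induced by the morphism of Hodge structures $[Z]^*\colon\HH^3(A,\Q)\to\HH^3(Y,\Q)$.
\end{enumerate}
A smooth $k$-variety $Y$ is a limit of smooth $k_0$-varieties with \'etale transition maps. Hence $Z^*\omega_A$ is also defined for such a $Y$, as a section of $\Omega^3_{Y/k_0}$.

\subsection{Lawson homology.}
\label{chow}

The effective one-cycles on $X_\C$ form the Chow monoid, a disjoint union of connected projective varieties defined over $k$. A morphism from a smooth variety $W$ to one of them determines a class in $\CH^3(W\times X)$, compatibly with pullback (\cite[Section I.3]{Kollar}). The group $L_1H_3(X_\C)$ is the fundamental group of the group completion of the Chow monoid. It is the filtered colimit of the groups $\HH_1(M(\C),\Z)$, where $M$ runs through the connected components and the transition maps add an effective cycle (\cite{Friedlander}). This makes it a colimit of mixed Hodge structures (\cite{FM}).

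We will need the following result of Deligne.

\begin{prop}[{\cite[Proposition 8.2.5]{Deligne}}]
\label{descent}
Let $M$ be a projective complex variety. Let $M_0\to M$ and $(e_1,e_2)\colon M_1\to M_0\times_MM_0$ be surjective, with $M_0$ and $M_1$ smooth and projective, possibly disconnected. Then the sequence
\[\HH^1(M,\Q)\to\HH^1(M_0,\Q)\xrightarrow{e_1^*-e_2^*}\HH^1(M_1,\Q)\]
is exact.
\end{prop}

\section{A one-form on families of one-cycles.}
\label{form}

\subsection{Construction of the one-form.}

Let $W$ be a smooth $k$-variety and let $Z\in\CH^3(W\times_kX)$. Put $Y=W\times_kE_s$. Since $Y\to W$ is smooth of relative dimension one, there is a canonical surjection
\[\Omega^3_{Y/k_0}\to\Omega^2_{W/k_0}\otimes_{\mathcal O_W}\Omega^1_{Y/W}.\]
The image of $Z^*\omega_A$ is $\Psi(Z)\otimes\omega_s$ for a unique $\Psi(Z)\in\HH^0(W,\Omega^2_{W/k_0})$. As $\Omega^1_{k/k_0}=k\,ds$, we also have an exact sequence
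\begin{equation}
\label{ds}
0\to\Omega^1_{W/k}\xrightarrow{ds\wedge-}\Omega^2_{W/k_0}\to\Omega^2_{W/k}\to0.
\end{equation}

\begin{lem}
\label{level}
The image of $\Psi(Z)$ in $\HH^0(W,\Omega^2_{W/k})$ is zero.
\end{lem}
\begin{proof}
By compactifying $W$ and extending $Z$, we may assume that $W$ is projective. Extend the scalars from $k$ to $\C$. A K\"unneth component of $[Z]^*$ is a morphism of Hodge structures
\[V:=\HH^1(E_a)\otimes\HH^1(E_b)\otimes\HH^1(E_{a'})\otimes\HH^1(E_s)^\vee\to\HH^2(W).\]
By property 3 of Section \ref{mumford}, it suffices to show that this morphism vanishes. The four curves are pairwise non-isogenous and have no complex multiplication, so the Hodge group of their product is $\mathrm{SL}_2^4$ (\cite{Imai}). Hence $V$ is simple. It has a nonzero component of type $(3,-1)$, so it does not embed in $\HH^2(W)$.
\end{proof}

\begin{defi}
We denote by $\varphi(Z)\in\HH^0(W,\Omega^1_{W/k})$ the unique form such that $\Psi(Z)=ds\wedge\varphi(Z)$. It exists by \eqref{ds} and Lemma \ref{level}.
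\end{defi}

The form $\varphi(Z)$ is additive in $Z$ and commutes with pullback along morphisms of smooth $k$-varieties. In particular it vanishes on constant families. The group $\CH_1(X_\C)$ is the colimit of the $\CH^3(\Spec R\times_kX)$ over the smooth $k$-subalgebras $R$ of $\C$. We therefore obtain a linear map
\[\varphi\colon\CH_1(X_\C)\to\Omega^1_{\C/k}.\]
Any point $w\in W(\C)$ factors through some $\Spec R$, so that
\begin{equation}
\label{fibre}
\varphi(Z_w)=w^*\varphi(Z).
\end{equation}

\subsection{What a bound on the irregularity implies.}

\begin{defi}
Let $T$ be a smooth projective connected curve over $k$. A form in $\HH^0(T,\Omega^1_{T/k})$ is \emph{$g$-small} if it is a finite sum $\sum h_i^*\xi_i$, where $h_i\colon T\to B_i$ is a morphism to an abelian variety over $k$ of dimension at most $g$ and $\xi_i\in\HH^0(B_i,\Omega^1_{B_i/k})$.
\end{defi}

\begin{lem}
\label{albanese}
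Let $\alpha\in A_1(X_\C)_{\leqslant g}$. Then $\varphi(\alpha)$ is a finite sum $\sum\beta_i^*\xi_i$, where $B_i$ is an abelian variety over $k$ of dimension at most $g$, $\beta_i\in B_i(\C)$ and $\xi_i\in\HH^0(B_i,\Omega^1_{B_i/k})$.
\end{lem}
\begin{proof}
We may assume that $\alpha=\Gamma_P-\Gamma_Q$, for a family $\Gamma$ over a complex variety $W$ with $q(W)\leqslant g$. The variety $W$ need not be defined over $k$. Spread $W$ and $\Gamma$ out over a smooth $k$-subalgebra of $\C$ and compactify the total space. This gives a smooth projective connected $k$-variety $\wcal$, a class $Z\in\CH^3(\wcal\times_kX)$ and a morphism $\iota\colon W\to\wcal_\C$ with $\Gamma=\iota^*Z$.

Let $\mathrm{alb}\colon\wcal\to\Alb(\wcal)$ be an Albanese map. We have $\varphi(Z)=\mathrm{alb}^*\xi$ for an invariant form $\xi$. By \eqref{fibre} and the additivity of invariant forms,
\[\varphi(\alpha)=\beta^*\xi,\qquad\text{where }\beta=\mathrm{alb}(\iota P)-\mathrm{alb}(\iota Q).\]
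The point $\beta$ lies in the image of $\Alb(W)\to\Alb(\wcal)_\C$. This image is an abelian subvariety of dimension at most $g$. Like every abelian subvariety of $\Alb(\wcal)_\C$, it is defined over the algebraically closed field $k$.
\end{proof}

\begin{prop}
\label{criterion}
Assume that $A_1(X_\C)=A_1(X_\C)_{\leqslant g}$. Then $\varphi(Z)$ is $g$-small for every smooth projective connected curve $T$ over $k$ and every $Z\in\CH^3(T\times_kX)$.
\end{prop}
\begin{proof}
Choose $P\in T(\C)\setminus T(k)$ and $Q\in T(k)$. By \eqref{fibre} and Lemma \ref{albanese},
\[P^*\varphi(Z)=\varphi(Z_P-Z_Q)=\sum\beta_i^*\xi_i\quad\text{in }\Omega^1_{\C/k}.\]
The points $P$ and $\beta_i$ are defined over a finitely generated extension $L$ of $k$, and $\Omega^1_{L/k}$ injects in $\Omega^1_{\C/k}$. On a suitable smooth projective model of $L$ they become morphisms, the first of which is surjective. Restricting to a general curve in this model, we find a finite cover $\nu\colon T'\to T$ and morphisms $\beta_i\colon T'\to B_i$ with $\nu^*\varphi(Z)=\sum\beta_i^*\xi_i$. Let $h_i\colon T\to B_i$ be the sum of $\beta_i$ over the fibres of $\nu$. Taking traces gives $\deg(\nu)\,\varphi(Z)=\sum h_i^*\xi_i$.
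\end{proof}

\section{Two triangles and an isogeny.}
\label{triangles}

\subsection{The curve of a triangle.}

In this subsection only, $a$, $b$ and $c$ denote arbitrary points of $\Lambda$.

We view a polynomial $p=p_2t^2+2p_1t+p_0$ as the vector field $p\,\partial_t$ on $\PP^1$, and we set $\langle p,p\rangle=p_1^2-p_0p_2$. The group $\mathrm{PGL}_2$ acts on this three-dimensional quadratic space as its special orthogonal group. Let $p,q$ be unit vectors with $\langle p,q\rangle=c\in\Lambda$. A unique element of $\mathrm{PGL}_2$ carries $(p,q)$ to the pair $(2t,\,t^2+2ct+c^2-1)$. It identifies the double cover $y^2=pq$ with $E_c$, and $dt/y$ with $\omega_c$. In particular $p$ and $q$ have four distinct zeros on $\PP^1$.

\begin{constr}
Put
\[G(a,b,c)=a^2+b^2+c^2-2abc-1=(ac-b)^2-(a^2-1)(c^2-1),\]
and let $\Delta\subset\Lambda^3\times\A^1$ be the variety of the $(a,b,c,z)$ such that $z^2=G(a,b,c)$. To a point of $\Delta$ we attach the triangle of unit vectors
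\[p=2t,\qquad q=t^2+2ct+c^2-1,\qquad r=\frac{ac-b-z}{c^2-1}\,t^2+2at+(ac-b+z).\]
One has $\langle p,r\rangle=a$, $\langle q,r\rangle=b$ and $\langle p,q\rangle=c$. The equations
\[u^2=p,\qquad v^2=q,\qquad w^2=r\]
define a $(\Z/2)^3$-cover of $\PP^1$ branched at six distinct points. These covers form a smooth projective family of curves over $\Delta$. Setting $y=uw$, $y=vw$ and $y=uv$ gives finite morphisms $f_a$, $f_b$ and $f_c$ from this family to $E_a$, $E_b$ and $E_c$.
\end{constr}

When $z=0$ the triangle is flat, and it can be moved to first order without changing its sides. Fix a complex point $(a,b,c,0)$ of $\Delta$ and let $C$ be the curve above it. Let $C_1$ be the restriction of the family to $\Spec\C[z]/(z^2)$, with $a,b,c$ kept constant. Denote by $\theta_a,\theta_b,\theta_c$ the pullbacks of $\omega_a,\omega_b,\omega_c$ to $C_1$, seen as sections of the rank two bundle $\Omega^1_{C_1/\C}|_C$.

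\begin{lem}
\label{wedge}
There are nonzero constants $\kappa,\kappa'$ such that
\[\theta_a\wedge\theta_b=\kappa\,\theta_c\wedge dz\qquad\text{and}\qquad\theta_c\wedge\theta_a=\kappa'\,\theta_b\wedge dz.\]
\end{lem}
\begin{proof}
We work at the generic point of $C$, with the coordinates $t$ and $z$, and we write a dot for $\partial_t$. Let $n=\partial_zr=1-t^2/(c^2-1)$. One computes $\dot pq-p\dot q=2(c^2-1)n$. At $z=0$ the vector $r$ lies in the plane spanned by $p$ and $q$, and is proportional to neither. Hence there are nonzero constants $m_a,m_b,m_c$ such that, at $z=0$,
\[\dot pr-p\dot r=m_an,\qquad\dot qr-q\dot r=m_bn,\qquad\dot pq-p\dot q=m_cn.\]
These equations give $m_bp-m_aq+m_cr=0$.

The form $f_a^*\omega_a$ on $C_1$ can be written $dt/(uw)+h\,dz$, with $h$ a rational function on $C$. It is closed, so
\[\dot h=\partial_z\Big(\frac1{uw}\Big)=-\frac{n}{2r\,uw}=-\frac1{m_a}\,\partial_t\Big(\frac uw\Big).\]
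The involution $w\mapsto-w$ changes the sign of $f_a^*\omega_a$, hence that of $h$. Therefore $h=-u/(m_aw)$. The same computation applies to $f_b$, and $f_c$ does not depend on $z$. We obtain
\[\theta_a=\frac{dt-(p/m_a)\,dz}{uw},\qquad\theta_b=\frac{dt-(q/m_b)\,dz}{vw},\qquad\theta_c=\frac{dt}{uv}.\]
It follows that
\[\theta_a\wedge\theta_b=\frac{m_bp-m_aq}{m_am_b}\,\frac{dt\wedge dz}{r\,uv}=-\frac{m_c}{m_am_b}\,\theta_c\wedge dz\]
and
\[\theta_c\wedge\theta_a=-\frac1{m_a}\,\frac{dt\wedge dz}{vw}=-\frac1{m_a}\,\theta_b\wedge dz.\qedhere\]
\end{proof}

\subsection{The parameter surface.}

From now on $a,b,a'$ are again the fixed elements of $k_0$. We choose a prime number $N\equiv1\pmod4$.

\begin{lem}
\label{modular}
There exist a connected curve $D^\circ$ over $\overline\Q$, finite \'etale maps $c,c'\colon D^\circ\to\Lambda$ of degree $N+1$, and an isogeny $\rho\colon E_{c'}\to E_c$ of degree $N$ over $D^\circ$, whose kernels at the points of a fibre of $c'$ are pairwise distinct.
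\end{lem}
\begin{proof}
Let $\Pi\subset\mathrm{SL}_2(\Z)$ be the monodromy group of $\ecal\to\Lambda$. It maps isomorphically onto $\Gamma(2)/\{\pm1\}$, and $\ecal$ is the universal elliptic curve over $\Lambda(\C)=\Pi\backslash\mathfrak H$, where $\mathfrak H$ is the upper half-plane. As $\Pi$ has index two in $\Gamma(2)$, it contains the subgroup generated by the squares, which is $\Gamma(4)$. Since $N\equiv1\pmod4$, conjugation by $\mathrm{diag}(N,1)$ sends $\Pi\cap\Gamma_0(N)$ into $\Pi$. Take $D^\circ=(\Pi\cap\Gamma_0(N))\backslash\mathfrak H$, the maps induced by $\tau\mapsto\tau$ and $\tau\mapsto N\tau$, and the isogeny $\C/(\Z+N\tau\Z)\to\C/(\Z+\tau\Z)$. Through $c'$, this curve classifies the subgroups of order $N$ of $E_{c'}$.
\end{proof}

Let $D$ be the smooth compactification of $D^\circ$. On $D\times\A^1_{k_0}$, with second coordinate $s$, consider the rational functions
\[F=G(a,b,c)\qquad\text{and}\qquad F'=G(a',s,c').\]
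As a polynomial in $c$, $G(a,b,c)$ is monic of degree two, with discriminant $4(a^2-1)(b^2-1)$ and with values $(a\mp b)^2$ at $c=\pm1$. Thus $F$ has poles of even order and $2(N+1)$ simple zeros on $D$, all in $D^\circ$. The same holds for $F'$ when $s\notin\{\pm1,\pm a'\}$. We call the zeros of $F$ the \emph{fixed points} and those of $F'$ the \emph{moving points}.

Choose a fixed point $d_0$, put $c_0'=c'(d_0)$, and let $s_0\in k_0$ be a root of $G(a',s,c_0')$. The number $c_0'$ is algebraic over $\Q(a,b)$, so $a'$ is transcendental over $\Q(c_0')$. It follows that $s_0$ is a simple root and that $s_0\notin\{\pm1,\pm a'\}$.

\begin{lem}
\label{single}
For $s=s_0$, the point $d_0$ is the only fixed point which is also a moving point.
\end{lem}
\begin{proof}
The two roots of $G(x,y,-)$ have sum $2xy$ and product $x^2+y^2-1$, so $x$ and $y$ are algebraic over the field that these roots generate. This has two consequences. First, the two roots of $G(a,b,-)$ are algebraically independent. Second, the root of $G(a',s_0,-)$ other than $c_0'$ is transcendental over $\Q(a,b)$.

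Let $d$ be both fixed and moving. As $c'(d)$ is algebraic over $\Q(a,b)$, the second fact gives $c'(d)=c_0'$. Then $E_{c(d)}$ and $E_{c(d_0)}$ are isogenous, so the first fact gives $c(d)=c(d_0)$. This number is transcendental, so the curves have no complex multiplication. The two isogenies $\rho_d$ and $\rho_{d_0}$ therefore agree up to sign. They have the same kernel, whence $d=d_0$.
\end{proof}

\begin{constr}
\label{surface}
Let $S\subset\A^1_{k_0}$ be the complement of $\pm1$, $\pm a'$, and of the finitely many values other than $s_0$ at which a moving point meets a fixed point. Let $\tcal$ be the normalisation of $D\times S$ in the extension
\[z^2=F,\qquad z'^2=F'.\]
The two branch divisors are \'etale over $S$. By Lemma \ref{single} they meet only at $(d_0,s_0)$, and they do so transversally because $s_0$ is a simple root. Hence $\tcal$ is a smooth surface, with a single point $x$ above $(d_0,s_0)$, at which $z,z'$ are local coordinates. The projective morphism $\tcal\to S$ has connected fibres and is smooth away from $x$. Near $x$ we have
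\[s-s_0=\lambda z^2+\lambda'z'^2+\cdots\]
with $\lambda\lambda'\neq0$, so $x$ is a nondegenerate critical point. Note also that the first infinitesimal neighbourhood of $x$ is contracted to the point $(d_0,s_0)$ of $D\times S$.

We put $T=\tcal\times_S\Spec k$. It is a smooth projective connected curve over $k$.
\end{constr}

\subsection{The family of cycles and its period.}

\begin{constr}
\label{cycle}
Let $\tcal^\circ\subset\tcal$ be the preimage of $D^\circ$. It has two maps to $\Delta$, namely $(a,b,c,z)$ and $(a',s,c',z')$. Let $\ccal$ and $\ccal'$ be the two resulting families of curves over $\tcal^\circ$, and let
\[\kcal=\ccal\times_{E_c}\ccal'\]
be the fibre product of $f_c$ and $\rho\circ f_{c'}$. We have morphisms
\[f=(f_a,f_b,f_{a'})\colon\kcal\to A\qquad\text{and}\qquad\pi=f_s\colon\kcal\to\tcal^\circ\times_S\ecal.\]
The map $\pi$ is finite and flat. It is \'etale above a general point of each fibre of $\tcal^\circ\times_S\ecal\to\tcal^\circ$. Let $\mathcal Z$ be the closure of the effective cycle $(\pi,f)_*[\kcal]$ in $(\tcal\times_S\ecal)\times A$, and let $Z\in\CH^3(T\times_kX)$ be its restriction over $\Spec k$.
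\end{constr}

The variety $\tcal\times_S\ecal$ is a smooth threefold over $k_0$. We can therefore write $\mathcal Z^*\omega_A=\Psi\wedge\omega_s$ with $\Psi$ a regular two-form on $\tcal$. By definition, $\Psi$ restricts to $\Psi(Z)$ on $T$. For $\sigma\in S(\C)\setminus\{s_0\}$, let $\varphi_\sigma$ be the form $\Psi/ds$ on the fibre $T_\sigma$. These forms are the specialisations of $\varphi(Z)$.

\begin{prop}
\label{period}
The form $\Psi$ does not vanish at $x$. Consequently, if $\sigma$ is close enough to $s_0$ and $\delta\in\HH_1(T_\sigma,\Z)$ is the vanishing cycle of $x$, then $\int_\delta\varphi_\sigma\neq0$.
\end{prop}
\begin{proof}
We compute at the points of $\kcal$ above $x$ where $\pi$ is \'etale. On the first infinitesimal neighbourhood of $x$, the functions $c,c',s$ and the isogeny $\rho$ are constant. Hence Lemma \ref{wedge} applies to both triangles, and $\theta_c=\mu\,\theta_{c'}$ on $\kcal$, where $\rho^*\omega_c=\mu\,\omega_{c'}$ with $\mu\neq0$. Using the first formula of the lemma for $\ccal$ and the second for $\ccal'$, we find
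\[f^*\omega_A=\theta_a\wedge\theta_b\wedge\theta_{a'}=\kappa\mu\;\theta_{c'}\wedge dz\wedge\theta_{a'}=\kappa\kappa'\mu\;dz\wedge dz'\wedge\theta_s.\]
At these points $f^*\omega_A$ is thus a fixed nonzero multiple of $\pi^*(dz\wedge dz'\wedge\omega_s)$. Its trace along $\pi$ is $\mathcal Z^*\omega_A$, by property 2 of Section \ref{mumford}. This gives
\[\Psi(x)=\deg(\pi)\,\kappa\kappa'\mu\;dz\wedge dz'\neq0.\]

Now choose holomorphic coordinates at $x$ such that $s-s_0=y_1y_2$, and write $\Psi=h\,dy_1\wedge dy_2$. Then $\varphi_\sigma=h\,dy_2/y_2$ near $x$. Its period on $\delta$ tends to $\pm2\pi i\,h(x)\neq0$ as $\sigma$ tends to $s_0$.
\end{proof}

\subsection{The orbit of the vanishing cycle.}

Let $\sigma$ be close to $s_0$ and put $S^\circ=S\setminus\{s_0\}$.

\begin{lem}
\label{orbit}
The orbit of $\delta$ under $\pi_1(S^\circ(\C),\sigma)$ contains linearly independent classes $\delta_0=\delta,\delta_1,\dots,\delta_N$ such that $\delta_i\cdot\delta_j\neq0$ for $i\neq j$.
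\end{lem}
\begin{proof}
Let $e$ be the moving point close to $d_0$. The cycle $\delta$ is the preimage in $T_\sigma$ of a short arc from $d_0$ to $e$.

We first show that the monodromy orbit of $e$ has at least $N+1$ elements. Its cardinality is the degree over $S$ of the irreducible component $R$ of the curve $F'=0$ that contains $(e,\sigma)$. This component dominates $D$, so it has degree at least $N+1$ over the $c'$-line. It also dominates the smooth conic $G(a',s,c')=0$, which has degree two over both the $s$-line and the $c'$-line. Hence $R$ has the same degree over these two lines, which proves the claim.

Parallel transport along a loop in $S^\circ(\C)$ covers a diffeomorphism of $D(\C)$ that fixes each fixed point and permutes the moving points. So the orbit of $\delta$ contains classes $\delta_0=\delta,\dots,\delta_N$ lying above embedded arcs from $d_0$ to $N+1$ distinct moving points, whose interiors avoid the branch points. We may put these arcs in general position.

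Let $\overline T_\sigma$ be the double cover of $D$ obtained by adjoining $zz'$. The map $T_\sigma\to\overline T_\sigma$ is \'etale of degree two, and $\delta_i$ is the preimage of the circle $\overline\delta_i\subset\overline T_\sigma$ above the $i$-th arc. For $i\neq j$, the circles $\overline\delta_i$ and $\overline\delta_j$ meet once above $d_0$ and twice above each other crossing of the arcs. Hence $\frac12\,\delta_i\cdot\delta_j=\overline\delta_i\cdot\overline\delta_j$ is odd. Modulo two, the matrix $(\frac12\,\delta_i\cdot\delta_j)$ is therefore $I+J$, where all the entries of $J$ are $1$. As $N+1$ is even, $(I+J)^2=I$ modulo two. The $\delta_i$ are thus linearly independent.
\end{proof}

\begin{cor}
\label{big}
Let $L\subset\HH^1(T_\sigma,\Q)$ be a subspace stable under a subgroup of finite index of $\pi_1(S^\circ(\C),\sigma)$. If $\dim L\leqslant N$, then every element of $L$ vanishes on $\delta$.
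\end{cor}
\begin{proof}
Identify $L$ with a subspace of $\HH_1(T_\sigma,\Q)$ by Poincar\'e duality. Since $x$ is the only critical point above $s_0$, the Picard--Lefschetz formula shows that the transvection along $\delta$ belongs to the monodromy group. So do its conjugates, the transvections along the $\delta_i$. A nonzero power of each of them preserves $L$. Hence $L$ contains $\delta_i$ as soon as it is not orthogonal to $\delta_i$. If $L$ were not orthogonal to $\delta$, it would contain $\delta$, then all the $\delta_i$ by Lemma \ref{orbit}, and its dimension would exceed $N$.
\end{proof}

\begin{prop}
\label{notsmall}
If $2g\leqslant N$, the form $\varphi(Z)$ of Construction \ref{cycle} is not $g$-small.
\end{prop}
\begin{proof}
Suppose that $\varphi(Z)=\sum h_i^*\xi_i$, with $h_i\colon T\to B_i$ and $\dim B_i\leqslant g$. The abelian varieties, the morphisms, the forms and this equality spread out over a connected $k_0$-curve $U$ which is \'etale over $S^\circ$. The image of $U$ is cofinite, so we can choose $\tilde\sigma\in U(\C)$ whose image $\sigma$ is as close to $s_0$ as we wish. The image of $\pi_1(U(\C),\tilde\sigma)$ has finite index in $\pi_1(S^\circ(\C),\sigma)$. It preserves the subspaces
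\[h_i^*\HH^1(B_{i,\tilde\sigma},\Q)\subset\HH^1(T_\sigma,\Q),\]
which have dimension at most $2g$. By Corollary \ref{big} we get $\int_\delta\varphi_\sigma=0$, contradicting Proposition \ref{period}.
\end{proof}

\section{Unboundedness and applications.}
\label{applications}

\subsection{Chow groups.}

\begin{thm}
\label{main}
For every $g$, we have $A_1(X_\C)_{\leqslant g}\neq A_1(X_\C)$.
\end{thm}
\begin{proof}
Choose a prime $N\equiv1\pmod4$ with $N\geqslant2g$, and combine Propositions \ref{criterion} and \ref{notsmall}.
\end{proof}

\begin{cor}
There is no smooth projective connected complex variety $W$ such that $A_1(X_\C)$ is spanned by the images of the groups $A_0(W^m)$, $m\geqslant1$, under all correspondences.
\end{cor}
\begin{proof}
By changing one coordinate at a time, we see that $A_0(W^m)$ is spanned by families over $W$. So all these images lie in $A_1(X_\C)_{\leqslant q(W)}$.
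\end{proof}

\begin{cor}
\label{others}
If $1\leqslant r\leqslant n-3$, there is a smooth projective complex variety $Y$ of dimension $n$ with $A_r(Y)_{\leqslant g}\neq A_r(Y)$ for all $g$. There is also a smooth projective rational variety with this property for $r=2$.
\end{cor}
\begin{proof}
Take $Y=X_\C\times\PP^{n-4}$ in the first case, and the blow-up of $\PP^9$ along a copy of $X_\C$ in the second. By the projective bundle and blow-up formulas, there is a surjection $A_r(Y)\to A_1(X_\C)$ induced by a correspondence. It sends $A_r(Y)_{\leqslant g}$ into $A_1(X_\C)_{\leqslant g}$.
\end{proof}

\subsection{Hodge structures on the space of cycles.}

\begin{lem}
\label{periods}
Let $T$ be a smooth projective connected curve over $k$, let $T\to M$ be a $k$-morphism to a connected component of the Chow monoid, and let $Z$ be the associated family. If $\gamma\in\HH_1(T(\C),\Q)$ maps to zero in $L_1H_3(X_\C)\otimes\Q$, then $\int_\gamma\varphi(Z)=0$.
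\end{lem}
\begin{proof}
By Section \ref{chow}, the class $\gamma$ dies in the homology of some component after we add a constant effective cycle to $Z$. We may move that cycle within its connected component, and so assume that it is defined over $k$. Adding it does not change $\varphi(Z)$. We may therefore assume that $\gamma$ dies in $\HH_1(M(\C),\Q)$.

Choose $M_0$ and $M_1$ over $k$ as in Proposition \ref{descent}, in such a way that $T$ is one of the connected components of $M_0$. Let $Z_0$ be the family over $M_0$. We have $e_1^*Z_0=e_2^*Z_0$, hence $e_1^*\varphi(Z_0)=e_2^*\varphi(Z_0)$. The cohomology class of $\varphi(Z_0)$ thus comes from $\HH^1(M(\C),\C)$. The same is then true of its restriction $\varphi(Z)$ to $T$, which consequently vanishes on $\gamma$.
\end{proof}

\begin{thm}
\label{lawson}
For every $g$, there is a simple complex abelian variety $B$ of dimension greater than $g$ such that the Hodge structure $\HH_1(B,\Q)$ embeds in $L_1H_3(X_\C)\otimes\Q$.
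\end{thm}
\begin{proof}
Take $T$ and $Z$ as in Construction \ref{cycle}, with $N\geqslant2g$. The cycle $Z$ is effective and its components dominate $T$, so it defines a morphism from $T$ to the Chow monoid. Write
\[\HH_1(T(\C),\Q)=H'\oplus H'',\]
where $H'$ is the sum of the simple Hodge substructures of dimension at most $2g$ and $H''$ is the sum of the others. This decomposition comes from abelian subvarieties of the Jacobian of $T$, which are defined over $k$.

If all the periods of $\varphi(Z)$ on $H''$ were zero, then $\varphi(Z)$ would come from a quotient of the Jacobian whose simple factors have dimension at most $g$. It would be $g$-small, which Proposition \ref{notsmall} excludes. By Lemma \ref{periods}, the morphism of mixed Hodge structures $H''\to L_1H_3(X_\C)\otimes\Q$ is therefore nonzero. It is then injective on one of the simple summands of $H''$, and this summand is $\HH_1(B,\Q)$ for an abelian variety $B$ as required.
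\end{proof}

\begin{thebibliography}{ACV19}

\bibitem[ACV19]{ACV}
Jeffrey Achter, Sebastian Casalaina-Martin, and Charles Vial.
Parameter spaces for algebraic equivalence.
\emph{Int. Math. Res. Not.}, (6):1863--1893, 2019.

\bibitem[Bar89]{Bardelli}
Fabio Bardelli.
Curves of genus three on a general abelian threefold and the non-finite generation of the Griffiths group.
In \emph{Arithmetic of complex manifolds}, Lecture Notes in Math. 1399. Springer, 1989.

\bibitem[BS83]{BS}
Spencer Bloch and V. Srinivas.
Remarks on correspondences and algebraic cycles.
\emph{Amer. J. Math.}, 105:1235--1253, 1983.

\bibitem[BST97]{BST}
Joe Buhler, Chad Schoen, and Jaap Top.
Cycles, $L$-functions and triple products of elliptic curves.
\emph{J. Reine Angew. Math.}, 492:93--133, 1997.

\bibitem[Cle83]{Clemens}
Herbert Clemens.
Homological equivalence, modulo algebraic equivalence, is not finitely generated.
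\emph{Inst. Hautes \'Etudes Sci. Publ. Math.}, 58:19--38, 1983.

\bibitem[CP95]{CP}
Alberto Collino and Gian Pietro Pirola.
The Griffiths infinitesimal invariant for a curve in its Jacobian.
\emph{Duke Math. J.}, 78:59--88, 1995.

\bibitem[Del74]{Deligne}
Pierre Deligne.
Th\'eorie de Hodge, III.
\emph{Inst. Hautes \'Etudes Sci. Publ. Math.}, 44:5--77, 1974.

\bibitem[EP94]{EP}
H\'el\`ene Esnault and Kapil Paranjape.
Remarks on absolute de Rham and absolute Hodge cycles.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 319:67--72, 1994.

\bibitem[FM94]{FM}
Eric Friedlander and Barry Mazur.
Filtrations on the homology of algebraic varieties.
\emph{Mem. Amer. Math. Soc.}, 110(529), 1994.

\bibitem[Fri91]{Friedlander}
Eric Friedlander.
Algebraic cycles, Chow varieties, and Lawson homology.
\emph{Compositio Math.}, 77:55--93, 1991.

\bibitem[GG05]{GG}
Mark Green and Phillip Griffiths.
\emph{On the tangent space to the space of algebraic cycles on a smooth algebraic variety}.
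Annals of Mathematics Studies 157. Princeton University Press, 2005.

\bibitem[HLP00]{HLP}
Everett Howe, Franck Lepr\'evost, and Bjorn Poonen.
Large torsion subgroups of split Jacobians of curves of genus two or three.
\emph{Forum Math.}, 12:315--364, 2000.

\bibitem[Hu09]{Hu}
Wenchuan Hu.
Infinitely generated Lawson homology groups on some rational projective varieties.
\emph{Proc. Amer. Math. Soc.}, 137:2251--2264, 2009.

\bibitem[Ima76]{Imai}
Hideo Imai.
On the Hodge groups of some abelian varieties.
\emph{K\=odai Math. Sem. Rep.}, 27:367--372, 1976.

\bibitem[Kol96]{Kollar}
J\'anos Koll\'ar.
\emph{Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[Mum69]{Mumford}
David Mumford.
Rational equivalence of $0$-cycles on surfaces.
\emph{J. Math. Kyoto Univ.}, 9:195--204, 1969.

\bibitem[Mur85]{Murre}
Jacob Murre.
Applications of algebraic $K$-theory to the theory of algebraic cycles.
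In \emph{Algebraic geometry, Sitges 1983}, Lecture Notes in Math. 1124. Springer, 1985.

\bibitem[Nor89]{Nori89}
Madhav Nori.
Cycles on the generic abelian threefold.
\emph{Proc. Indian Acad. Sci. Math. Sci.}, 99:191--196, 1989.

\bibitem[Voi03]{Voisin}
Claire Voisin.
\emph{Hodge theory and complex algebraic geometry II}.
Cambridge University Press, 2003.

\bibitem[Wal07]{Walker}
Mark Walker.
The morphic Abel--Jacobi map.
\emph{Compos. Math.}, 143:909--944, 2007.

\bibitem[Wei54]{Weil}
Andr\'e Weil.
Sur les crit\`eres d'\'equivalence en g\'eom\'etrie alg\'ebrique.
\emph{Math. Ann.}, 128:95--127, 1954.

\end{thebibliography}
\end{document}
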